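# Teardrop blow-up and resonant non-existence for the mean field flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castéras proved that the mean field flow on a closed surface converges if its energy stays bounded and $\rho\notin8\pi\mathbb N$. We study what happens when either hypothesis fails. For every non-resonant $\rho$, each divergent orbit concentrates exponentially fast at fewer than $\rho/8\pi$ fixed points. For $8\pi<\rho<16\pi$ we prove a sharp pointwise estimate and a Type I curvature bound. For $8\pi<\rho\le12\pi$, every divergent orbit converges after rescaling to a teardrop Ricci soliton with cone angle larger than $2\pi$, and concentrates at an explicit rate. No symmetry or smallness is assumed. Finally, on every closed surface and for every $k\ge1$, we construct smooth data for which the mean field equation with $\rho=8\pi k$ has no solution.

## 1. Introduction

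Let $(M,g)$ be a closed connected surface, $Q\in C^\infty(M)$ and $\rho=\int_MQ>0$. The mean field equation with a smooth positive weight can be written as
$$-\Delta v+Q=\rho e^v. \tag{1}$$
Castéras [C] studied the flow
$$\partial_te^v=\Delta v-Q+\rho e^v,\qquad \int_Me^{v(0)}=1. \tag{2}$$
It preserves $\int e^v$, and the energy $J=\frac12\int|\nabla v|^2+\int Qv$ satisfies $\dot J=-D$, where $D=\int v_t^2e^v$.

### Previous results

Solutions of (2) exist for all time. For $\rho>8\pi$ with $\rho\notin8\pi\mathbb N$, Castéras proved the following.

* **(C1)** If $J(v(t))$ is bounded below, then $v(t)$ converges in $H^2$ to a solution of (1).
* **(C2)** If $D(t_n)\to0$, then $v(t_n)$ is bounded in $H^2$.
* **(C3)** If $J(v(0))$ is sufficiently negative, then $J(v(t))\to-\infty$.

So a nonempty open set of initial data diverges.

Blow-up is known to occur in round bubbles of mass $8\pi$ for sequences of solutions [BM, LS, Li] and for the sequences with $D\to0$ studied in [C]. Malchiodi, Malizia and Martinazzi [MMM] recently proved this for all Palais–Smale sequences. The flow at $\rho=8\pi$ is studied in [LZ, BiL]. This theory does not describe the orbits in (C3), since they contain no Palais–Smale sequence with $t_n\to\infty$. As far as I know, neither the blow-up set nor the profile of these orbits had been determined for any $\rho>8\pi$.

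Geometrically, $e^vg$ evolves by a normalized Ricci flow twisted by the form $(2K_g-Q)\,dV$. Perelman-type estimates are known for nonnegative twists [CS]. Convergence of the conical Ricci flow to solitons is known for cone angles below $2\pi$ [PSSW]. For $\rho>8\pi$, however, the twist has negative integral and the limiting cone angle exceeds $2\pi$, so those results do not apply. Radial solutions of the planar equation were treated by Hsu [Hs].

Equation (1) is solvable for every $Q$ when $\rho\notin8\pi\mathbb N$ (Djadli [Dj]; see also Chen–Lin [CLn]). At $\rho=8\pi k$ there are sufficient conditions for existence [DJLW, CLn]. The only counterexample with smooth $Q$ that I know of is that of Kazdan and Warner [KW], on the sphere with $k=1$.

### New results

For $\rho>8\pi$, let $\beta>0$ be the unique solution of
$$\frac1\beta-\frac1{e^\beta-1}=\frac{4\pi}\rho,\qquad\text{and put}\qquad P(a)=\frac{\rho}{2\pi\beta}\Big(a-\frac{e^{\beta a}-1}{e^\beta-1}\Big).$$
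The function $P$ is strictly concave, vanishes at $0$ and $1$, and satisfies
$$P'-\beta P=2-\frac{\rho}{2\pi}a. \tag{3}$$
Let $a(r)$ solve $ra'=P(a)$ with $a(r)\sim\pi r^2$ as $r\to0$, and set
$$U(y)=\frac{P(a(|y|))}{2\pi|y|^2},\qquad y\in\mathbb R^2.$$
Then $U$ is smooth and radially decreasing, with a nondegenerate maximum $U(0)=1$. Also $\int U=1$ and $U\asymp(1+|y|)^{-\rho/2\pi}$. The metric $U|dy|^2$ is the *teardrop* shrinking Ricci soliton [Ha, Y]. Its cone point, at $y=\infty$, has angle $\rho/2-2\pi>2\pi$.

**Theorem 1.** *Let $\rho>8\pi$, $\rho\notin8\pi\mathbb N$, and let $v$ be any solution of (2) that does not converge. Put $\lambda(t)=\max_Me^{v(t)/2}$. The following hold as $t\to\infty$.*

**(a)** *We have $-J\asymp t$ and $\log\lambda\asymp t$. There are $\delta>0$ and a set $S\subset M$ with $1\le|S|<\rho/8\pi$ such that the integral of $e^{v(t)}$ outside any neighbourhood of $S$ is $O(e^{-\delta t})$. Its integral over $B_{Ce^{-\delta t}}(p)$ is at least $e^{-\rho}$ for each $p\in S$.*

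**(b)** *If $\rho<16\pi$, then $S=\{p\}$ and, uniformly on $M$,*
$$v(x,t)=2\log\lambda-\frac\rho{2\pi}\log\big(1+\lambda\,d(x,p)\big)+O(1). \tag{4}$$
*Moreover $J=-\frac{\rho(\rho-8\pi)}{4\pi}\log\lambda+O(1)$ and $|v_t|\le C$.*

**(c)** *If $\rho\le12\pi$, then*
$$\lambda(t)^{-2}\,e^{v(\exp_p(y/\lambda(t)),\,t)}\longrightarrow U(y)\quad\text{in }C^\infty_{\rm loc}(\mathbb R^2),$$
$$\frac{\max_M v}t\to4\pi\beta,\qquad \frac Jt\to-\frac{\beta\rho(\rho-8\pi)}2 .$$

Thus the flow does not obey $8\pi$-quantization. In case (c) a single non-round bubble carries the whole mass $\rho$. Its shape and exponential rate are independent of $M$, $g$ and the initial data, and depend on $Q$ only through $\rho$.

**Theorem 2.** *For every closed surface $(M,g)$ and every integer $k\ge1$ there is $Q\in C^\infty(M)$ with $\int Q=8\pi k$ for which (1) has no solution.*

So Djadli's theorem is sharp on every surface and at every resonant value. For such $Q$, no orbit of (2) converges.

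I do not determine the profile for general data when $\rho>12\pi$, nor the dynamics at resonance. The restriction $\rho\le12\pi$ is used once, in Proposition 7.

### Method

Part (b) combines a renormalized energy with a symmetrization argument of Bandle–Talenti type [Ba]. Part (c) rests on a new monotonicity formula in the plane. The monotone quantity extends the modified Ding functional of Tian and Zhu (see [BW]) to non-symmetric potentials, by means of weighted equilibrium energies.

The use of geodesic rays follows He [He] and Dervan–Székelyhidi [DS]. The rays are built as in Ross–Witt Nyström [RW], and the convexity argument follows Berndtsson–Lempert [BL]. In place of convexity of the Ding functional, we use convexity of the logarithm of the Bergman kernel at a barycentre.

Theorem 2 uses a sharply peaked weight, as in Malchiodi–Mayer [MM], and mass expansions in the spirit of [CLn].

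## 2. Basic estimates

Let $v$ be as in Theorem 1. After a time shift, $v$ is smooth up to $t=0$. Write $\bar v$ for its mean, and put
$$u=e^v,\qquad R=\rho-v_t,\qquad \kappa=Ru=Q-\Delta v .$$
Then $u_t=\rho u-\kappa$, $\int\kappa=\rho$, $\int R^2u=D+\rho^2$, and
$$R_t=u^{-1}\Delta R+R(R-\rho). \tag{5}$$
As in [C], the maximum principle gives $R\ge-Ce^{-\rho t}$. Hence
$$u(x,t+s)\le Ce^{\rho s}u(x,t)\qquad(s\ge0). \tag{6}$$
It follows that $\kappa\ge-C$ and $\int\kappa_+=\rho+O(e^{-\rho t})$. Green's formula therefore gives
$$v(x)=\bar v+\frac1{2\pi}\int\log\frac1{d(x,y)}\,\kappa_+(y)\,dy+O(1). \tag{7}$$
By (C1), $J\to-\infty$. By (C2), there is then $c_0>0$ such that
$$D(t)\ge c_0\quad\text{for large }t. \tag{8}$$

Let $-\Delta q=Q-\bar Q$ with $\bar q=0$. Then
$$J=\tfrac12\|\nabla(v+q)\|_2^2+\rho\bar v+\text{const}. \tag{9}$$
In particular $\bar v\le-c_0t/\rho+C$.

The sharp Moser–Trudinger inequality [F] states that $\log\int e^{w-\bar w}\le\frac1{16\pi}\|\nabla w\|_2^2+C$. Apply it to $w=\alpha(v+q)$ with $\alpha=8\pi/\rho<1$, and use $\int e^{\alpha v}\ge\lambda^{-2(1-\alpha)}$. After multiplying by $\rho/\alpha$ we obtain
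$$N(t):=J+A\log\lambda\ge-C,\qquad\text{where } A=\frac{\rho(\rho-8\pi)}{4\pi}. \tag{10}$$
By (8), (10) and (6),
$$c_0t-C\le-J\le A\log\lambda+C\le A\rho t/2+C .$$
This proves the rates in (a).

## 3. The blow-up set

Fix $n_0>\rho/2\pi$, and let $t$ be large and $r$ small. Suppose that $\int_{B_{2r}(x)}\kappa_+\le2\pi$. For $z\in B_r(x)$ we have
$$\log\frac1{d(z,y)}\le\log\frac1r+\mathbf 1_{B_{2r}(x)}(y)\log\frac{3r}{d(z,y)} .$$
So (7) and Jensen's inequality give, as in [BM],
$$\int_{B_r(x)}u\le Ce^{\bar v}r^{2-n_0}. \tag{11}$$

Put $\delta=c_0/(\rho(n_0+1))$, $r_t=e^{-\delta t}$ and $C_1=2/(1-e^{-\delta})$. For a measurable set $E\subset M$, write $E^r=\{x:B_r(x)\subset E\}$.

**Claim.** *If $t$ is large and $\int_Eu(t)\le e^{-\rho}$, then $\int_{E^{C_1r_t}}u(s)\le Cr_s$ for all $s\ge t+1$.*

Since $\partial_t(e^{-\rho t}u)=-e^{-\rho t}\kappa$, we have
$$\int_0^1e^{-\rho s}\int_E\kappa(t+s)\,ds\le e^{-\rho}.$$
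Hence $\int_E\kappa_+\le2\pi$ at some time in $[t,t+1]$. Cover $E^{2r_t}$ by $Cr_t^{-2}$ balls of radius $r_t$ centred in it. Apply (11) at that time, and then (6). This gives
$$\int_{E^{2r_t}}u(t+1)\le Ce^{-c_0t/\rho}r_t^{-n_0}=Cr_t\le e^{-\rho}.$$
We can therefore iterate. Since $2\sum_{j\ge0}r_{t+j}=C_1r_t$, the claim follows, using (6) at intermediate times.

Let $S$ be the set of points that have no neighbourhood $V$ with $\int_Vu(s)=O(r_s)$. By compactness, the mass outside any neighbourhood of $S$ is $O(r_s)$. In particular $S\ne\emptyset$. By the claim, each $p\in S$ satisfies $\int_{B_{2C_1r_t}(p)}u(t)>e^{-\rho}$ for all large $t$. So $S$ is finite.

We now use the improved Moser–Trudinger inequality [CLi, Dj]. If $l$ fixed sets at positive mutual distance each carry a definite fraction of $\int e^w$, then the constant $16\pi$ can be replaced by any number less than $16\pi l$. If $8\pi|S|>\rho$, this and (9) would bound $J$ from below. Hence $|S|<\rho/8\pi$, and (a) is proved. ∎

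## 4. Proof of Theorem 1(b)

In this section $8\pi<\rho<16\pi$.

### 4.1. A bubble with more than half the mass has all of it

**Lemma 3.** *Let $t_n\to\infty$ with $D(t_n)\le C$. Suppose that there are points $x_n$ and constants $K$ and $m>\rho/2$ such that*
$$\int_{B_{K/\lambda(t_n)}(x_n)}\kappa_+(t_n)\ge m .$$
*Then (4) holds at the times $t_n$ with $x_n$ in place of $p$, and $N(t_n)=O(1)$.*

*Proof.* Work at time $t_n$ and put $\ell(x)=1+\lambda d(x,x_n)$. By (7), there is a number $c_n$ such that
$$v(x)=c_n+\frac1{2\pi}\int\log\frac{\ell(y)}{\lambda d(x,y)}\,\kappa_+(y)\,dy+O(1). \tag{12}$$
At $x=x_n$ the integrand is nonnegative, so $c_n\le2\log\lambda+C$.

Suppose that $u\le C\lambda^2\ell^{-\alpha}$ for some $\alpha\in[0,2]$. This holds for $\alpha=0$. Given $x$, put $r=\ell(x)^{\alpha/2}/(2\lambda)$. With $d=d(x,y)$, split the kernel as
$$\log\frac{\ell(y)}{\lambda d}=\log_+\frac rd+\log\frac{\ell(y)}{\lambda\max(d,r)}. \tag{13}$$
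On $B_r(x)$ we have $\ell\ge\ell(x)/2$, so $u\le Cr^{-2}$ there. The first term therefore contributes at most
$$\Big(\int R^2u\Big)^{1/2}\Big(\int_{B_r(x)}u\log^2\frac rd\Big)^{1/2}\le C .$$

Since $\ell(y)\le\ell(x)+\lambda d$, the second term is at most $(1-\frac\alpha2)\log\ell(x)+C$ for every $y$. For $y\in B_{K/\lambda}(x_n)$ it is at most $-\log\ell(x)+C$. For large $n$, the mass of $\kappa_+$ outside this ball is at most $\rho/2$. Hence $u\le C\lambda^2\ell^{-\alpha'}$, where
$$2\pi\alpha'=m-\frac\rho2\Big(1-\frac\alpha2\Big).$$
The gain $\alpha'-\alpha$ is affine in $\alpha$. It is positive at $\alpha=0$ and at $\alpha=2$, because $m>\rho/2>4\pi$. After finitely many steps we reach an exponent larger than $2$. Cauchy–Schwarz then gives
$$\int|\kappa|\log\ell\le C. \tag{14}$$

Now use (13) with $\alpha=2$. Since $\ell(x)/2\le\lambda\max(d,r)\le2\ell(x)\ell(y)$, its second term equals $-\log\ell(x)+O(1+\log\ell(y))$. Also
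$$\Big(\int\kappa_+-\rho\Big)\log\ell=O(t_ne^{-\rho t_n}).$$
So $v=c_n-\frac\rho{2\pi}\log\ell+O(1)$. Taking the maximum gives $c_n=2\log\lambda+O(1)$, which proves (4).

Finally, $2J=\int v\kappa+\int Qv$. By (4) and (14), the first integral is $2\rho\log\lambda+O(1)$, and the second is $\rho(2-\frac\rho{2\pi})\log\lambda+O(1)$. Thus $J=-A\log\lambda+O(1)$. ∎

### 4.2. A subcritical bubble cannot concentrate

Blow-up limits solve
$$u_t=\Delta\log u+\rho u\quad\text{on }\mathbb R^2. \tag{15}$$

**Lemma 4.** *Let $u>0$ be a smooth solution of (15) for $t\ge t_0$, with $\Delta\log u<0$. Suppose that $u(y,t_0)\to0$ as $|y|\to\infty$, and that $\sup_t\int u<m_0:=8\pi/\rho$. Then $u$ is bounded.*

*Proof.* For $\tau>0$ put
$$\phi=\int(u-\tau)_+,\qquad\omega=|\{u>\tau\}|,\qquad F=-\int_{\{u>\tau\}}\Delta\log u .$$
The sets $\{u>\tau\}$ are bounded, locally uniformly in time, because $u_t\le\rho u$. Level sets of $u(\cdot,t)$ are null because $\Delta\log u<0$. So $\omega$ and $F$ are continuous, and $\phi$ is $C^1$, with
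$$\phi_\tau=-\omega,\qquad\phi_t=\rho(\phi+\tau\omega)-F .$$
At regular values, $\tau F=\int_{\{u=\tau\}}|\nabla u|$. The coarea formula, Cauchy–Schwarz and the isoperimetric inequality give
$$\phi_{\tau\tau}\ge\frac{4\pi\omega}{\tau F}$$
in the sense of distributions, on the set where $\omega>0$.

Let $\psi(\tau)=(\sqrt{m_0}-\sqrt{b\tau})_+^2$, with $b>0$ so small that $\phi(\cdot,t_0)\le\psi$. Let $\varepsilon>0$, and suppose that $\phi$ reaches $\psi+\varepsilon e^{2\rho t}$. This cannot happen for small $\tau$, nor for large $\tau$ on a bounded time interval. So there is a first contact point.

At that point $\phi_t\ge2\rho\varepsilon e^{2\rho t}$, $\omega=-\psi'>0$ and $\psi''\ge4\pi\omega/(\tau F)$. Computing with $\psi$, we find
$$F\ge\frac{-4\pi\psi'}{\tau\psi''}=8\pi\big(1-\sqrt{b\tau/m_0}\big)=\rho(\psi-\tau\psi').$$
Hence $\phi_t\le\rho\varepsilon e^{2\rho t}$, a contradiction. So $\phi\le\psi$, which gives $u\le m_0/b$. ∎

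### 4.3. The renormalized energy is bounded

**Proposition 5.** *Let $t_n,T_n\to\infty$, and suppose that $N(t_n+s)\ge N(t_n)-C$ for $0\le s\le T_n$. Then there is $s>0$ such that a subsequence of $t_n+s$ satisfies the hypotheses of Lemma 3.*

*Proof.* Put $\lambda_n=\lambda(t_n)$. By the hypothesis, (8) and (6),
$$c_0s\le\int_{t_n}^{t_n+s}D\le A\log\frac{\lambda(t_n+s)}{\lambda_n}+C\le C(1+s)\qquad(0\le s\le T_n). \tag{16}$$
For each integer $j\ge1$ and large $n$, choose $s_{n,j}\in[j+1,j+2]$ with $D(t_n+s_{n,j})\le C_j$. Let $x_{n,j}$ be a maximum point of $v(t_n+s_{n,j})$, and define
$$w_{n,j}(y,s)=v\big(\exp_{x_{n,j}}(y/\lambda_n),\,t_n+s\big)-2\log\lambda_n .$$

By (6), $w_{n,j}\le\rho s+C$. At $s=s_{n,j}$, the Laplacian of $w_{n,j}$ is bounded in $L^2_{\rm loc}$, and by (16)
$$w_{n,j}(0,s_{n,j})\ge2c_0j/A-C. \tag{17}$$
The elliptic Harnack inequality therefore bounds $w_{n,j}(\cdot,s_{n,j})$ from below on compact sets. By (6), such a bound also holds for $0\le s\le j+1$.

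So the equation for $w_{n,j}$ is locally uniformly parabolic. By the Krylov–Safonov and Schauder estimates, along a diagonal subsequence each $e^{w_{n,j}}$ converges in $C^\infty_{\rm loc}(\mathbb R^2\times(0,j+1))$. The limit $u_j$ solves (15), with $\int u_j\le1$ and $\kappa_j:=-\Delta\log u_j\ge0$.

At each time we have $\int\kappa_j>4\pi$. Otherwise the circular mean of $\log u_j$ would be at least $-2\log r-C$ for $r\ge1$, and $u_j$ would not be integrable, by Jensen's inequality.

Pass to a further subsequence along which each $\lambda_nd(x_{n,j},x_{n,j'})$ is bounded or tends to infinity. Call $j$ and $j'$ equivalent in the first case. At time $t_n+1$, different classes account for disjoint portions of $\kappa_+$, each of mass at least $4\pi$. So there are finitely many classes, and one of them is infinite.

Centre the rescaling at one fixed member of this class. We obtain a limit solution $u_\infty$ on all of $\mathbb R^2\times(0,\infty)$, and it is unbounded by (17). The strong maximum principle applied to (5) gives $\kappa_\infty>0$.

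By (16) and Fatou's lemma, $\liminf_nD(t_n+s)<\infty$ for almost every $s$. At such a time $\kappa_\infty\in L^2(\mathbb R^2)$. Harnack's inequality and $\int u_\infty\le1$ then imply that $u_\infty(y,s)\to0$ as $|y|\to\infty$.

Since $1/2<8\pi/\rho$, Lemma 4 shows that $\int u_\infty(s_1)>1/2$ for some $s_1$. Integrating $\partial_su_\infty=\rho u_\infty-\kappa_\infty$ gives
$$\int u_\infty(s_1)=\int_{s_1}^\infty e^{-\rho(s-s_1)}\int\kappa_\infty(s)\,ds .$$
So $\int\kappa_\infty(s)>\rho/2$ on a set of times of positive measure. Choose one such $s$ with $\liminf_nD(t_n+s)<\infty$. Since $\lambda(t_n+s)\asymp\lambda_n$ by (16), the proposition follows. ∎

Suppose that $N$ is unbounded above. Let $t_n+T_n$ be the first time at which $N=2n$, and let $t_n$ be the last earlier time at which $N=n$. By (6), $N(t+s)\le N(t)+C(1+s)$, so $t_n,T_n\to\infty$. Proposition 5 and Lemma 3 then give $n\le N(t_n+s)=O(1)$ along a subsequence, which is absurd.

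With (10), this proves $N=O(1)$, which is the energy formula in (b). It follows that
$$c_0s/A-C\le\log\frac{\lambda(t+s)}{\lambda(t)}\le\rho s/2+C\qquad(s\ge0). \tag{18}$$

Call a time *$L$-good* if (4) holds at that time for some centre, with error at most $L$. There is $L$ such that every interval $[t,t+L]$ with $t\ge L$ contains an $L$-good time. Otherwise there would be $t_n\ge n$ with no $n$-good time in $[t_n,t_n+n]$, contradicting Proposition 5 and Lemma 3.

Choose $L$-good times $\tau_i$ with gaps in $[1,L+1]$, and let $x_i$ be their centres. By (18) and (6),
$$\lambda(\tau_i)^2\le Cu(x_{i+1},\tau_{i+1})\le Cu(x_{i+1},\tau_i).$$
Hence $d(x_i,x_{i+1})\le C/\lambda(\tau_i)$. Summing with (18), we find that $x_i$ converges to a point $p$ with $d(x_i,p)\le C/\lambda(\tau_i)$. So (4) holds with centre $p$ at the times $\tau_i$.

For $\tau_i\le t\le\tau_{i+1}$, (6) gives $v(\tau_{i+1})-C\le v(t)\le v(\tau_i)+C$. This proves (4) for all large $t$.

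Consequently, for any $t_n\to\infty$, the functions
$$\lambda(t_n)^{-2}\,u\big(\exp_p(y/\lambda(t_n)),\,t_n+s\big) \tag{19}$$
subconverge in $C^\infty_{\rm loc}(\mathbb R^2\times\mathbb R)$. Each limit solves (15) and satisfies, with $\Lambda(s)^2=\max u(\cdot,s)$,
$$\int u=1,\qquad u\asymp\Lambda^2(1+\Lambda|y|)^{-\rho/2\pi},\qquad\Big|\log\frac{\Lambda(s)}{\Lambda(s')}\Big|\le C(1+|s-s'|). \tag{20}$$
By (4), maximum points of $v$ lie within $C/\lambda$ of $p$. So $\Lambda(s)=\lim\lambda(t_n+s)/\lambda(t_n)$, and in particular $\Lambda(0)=1$.

### 4.4. The curvature bound

It remains to prove that $R\le C$. For each $K$, interior estimates give $R\le C_K$ on $B_{K/\lambda}(p)$.

For a limit of (19), the circular mean of $\log u$ drops between radii $1$ and $K$ by at most $\frac{\log K}{2\pi}\int_{B_K}\kappa$. By (20) it drops by at least $\frac\rho{2\pi}\log K-C$. So $\int_{B_K}\kappa\ge\rho-C/\log K$. Given $\eta>0$, we can therefore choose $K$ so that $f=(R-C_K)_+$ satisfies $\int fu\le\eta$ for all large $t$.

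By (4), outside $B_{1/\lambda}(p)$ the metric $ug$ is uniformly equivalent to a constant multiple of $d(\cdot,p)^{-\rho/2\pi}g$. This is a fixed complete metric on $M\setminus\{p\}$, whose only end is bi-Lipschitz to a Euclidean end. It therefore satisfies the scale-invariant Sobolev inequality $\|\varphi\|_2\le C\|\nabla\varphi\|_1$ for compactly supported $\varphi$.

The same inequality thus holds uniformly for $ug$, for functions vanishing on $B_{1/\lambda}(p)$. Taking $\varphi=f^{3/2}$ and using Cauchy–Schwarz gives $\int f^3u\le C\eta\int|\nabla f|^2$. For small $\eta$, (5) now yields
$$\frac d{dt}\int f^2u\le-2\int|\nabla f|^2+2\int f^3u+C\le-\Big(\int f^2u\Big)^{3/2}+C .$$
Thus $\int R^2u\le C$ for all $t$.

Now $f_t\le\Delta_{ug}f+R_+(f+C_K)$ weakly. The potential $R_+$ is bounded in the subcritical space $L^\infty_tL^2_x$. Moreover $u_t\le Cu$, the metrics are uniformly equivalent on unit time intervals, and the Sobolev inequality applies to all truncations $(f-j)_+$ with $j\ge0$. The standard De Giorgi iteration on unit time intervals gives $f\le C$. This completes the proof of (b). ∎

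## 5. A Liouville theorem in the plane

In this section $8\pi<\rho\le12\pi$, and we identify $\mathbb R^2$ with $\mathbb C$.

**Theorem 6.** *Every smooth solution of (15) on $\mathbb C\times\mathbb R$ that satisfies (20) has the form $u=\Lambda^2U(\Lambda z)$ with $\Lambda(t)=\Lambda(0)e^{2\pi\beta t}$.*

### 5.1. Potentials and equilibrium measures

Call a smooth probability density $u\asymp(1+|z|)^{-\rho/2\pi}$ *admissible*. A *potential* of $u$ is a function $\Phi=\frac1{2\pi}\log|\cdot|*u+\text{const}$. The elementary bound
$$\Big|\log\frac{|z-w|}{1+|z|}\Big|\le\log_+\frac1{|z-w|}+\log(2+|w|) \tag{21}$$
shows that $\Phi=\frac1{2\pi}\log(1+|z|)+O(1)$. Put
$$Z=\int e^{-\rho\Phi},\qquad\nu=e^{-\rho\Phi}/Z,\qquad h=\log(u/\nu).$$
The function $h$ is bounded and depends only on $u$. Equation (15) reads $u_t=\Delta h$.

Let $h_*:(0,1)\to\mathbb R$ be the increasing rearrangement of $h$ with respect to the measure $u\,dz$. Then $n=e^{-h_*}$ is a nonincreasing probability density on $(0,1)$.

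For $0<a\le1$ define
$$\mathcal E_a(\Phi)=\inf_\mu\Big\{\int\Phi\,d\mu+\frac1{4\pi}\iint\log\frac1{|z-w|}\,d\mu\,d\mu\Big\},$$
where $\mu$ ranges over positive measures of mass $a$ with finite logarithmic moment. These numbers are bounded uniformly in $a$, since $|z-w|\le(1+|z|)(1+|w|)$. For $a=1$ the minimizer is $\mu_1=u\,dz$, because logarithmic energy is nonnegative on signed measures of mass zero.

For $a<1$ we use the following standard facts [ST, Chapter I; HM]. They require only that $\Phi=\frac1{2\pi}\log(1+|z|)+O(1)$ and $0\le\Delta\Phi\in L^\infty$.

> **(E)** There is a unique minimizer $\mu_a$. It has compact support, and $\mu_a\le\Delta\Phi$. Let $\psi_a$ be the largest subharmonic minorant of $\Phi$ that is at most $\frac a{2\pi}\log|z|+O(1)$ at infinity. Then $\psi_a=\frac1{2\pi}\log|\cdot|*\mu_a+\text{const}$, and $\psi_a=\Phi$ on $\operatorname{supp}\mu_a$.

In particular $\psi_a$ is $C^1$ and increases with $a$.

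We also use the following case of Berndtsson's theorem [B].

> **(B)** If $\varphi(\zeta,z)$ is plurisubharmonic on $\mathbb C^2$, then the logarithm of $\sup_F|F(0)|^2\big/\!\int|F|^2e^{-\varphi(\zeta,\cdot)}$, taken over nonzero entire functions $F$, is subharmonic in $\zeta$ or identically $-\infty$.

### 5.2. A sharp inequality

Translate so that $\int z\,\nu=0$. The function
$$\tilde\Phi(w)=\Phi(1/w)+\frac1{2\pi}\log|w|$$
is bounded near $0$, and its Laplacian $|w|^{-4}u(1/w)$ is bounded. So (E) applies to $\tilde\Phi$, and gives minorants $\tilde\psi_a$. For $0<a<1$ put
$$\chi_a(z)=\tilde\psi_{1-a}(1/z)+\frac1{2\pi}\log|z|,\qquad F_a=\{\chi_a=\Phi\}.$$
By (E), these have the following properties.

* The function $\chi_a$ is subharmonic on $\mathbb C$, is $C^1$ away from $0$, and satisfies $\chi_a\le\Phi$.
* It equals $\frac a{2\pi}\log|z|+O(1)$ near $0$ and $\frac1{2\pi}\log|z|+O(1)$ near infinity.
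* We have $\Delta\chi_a=a\delta_0+\sigma_a$, where $\sigma_a\le u\,dz$ has mass $1-a$ and is carried by $F_a$.
* The sets $F_a$ decrease as $a$ increases.

**Proposition 7.** *For every admissible $u$,*
$$\int_0^1a\,n(a)\,da\le\int_0^1\nu(F_a)\,da\le\frac{4\pi}\rho. \tag{22}$$

*Proof.* Since $\int_{F_a}u\ge1-a$ and $\nu=e^{-h}u$, rearrangement gives
$$\nu(F_a)\ge\int_a^1n. \tag{23}$$
Integrating in $a$ proves the first inequality.

For the second, fix an integer $l\ge2$, put $\chi_0=\Phi$, and define for $s\in\mathbb R$
$$\Phi^s=\max_{0\le j<l}\Big(\chi_{j/l}+\frac jl\,s\Big),\qquad\mathcal K(s)=\sup_F\frac{|F(0)|^2}{\int|F|^2e^{-\rho\Phi^s}} .$$
The function $\Phi^{\operatorname{Re}\zeta}(z)$ is plurisubharmonic on $\mathbb C^2$. By (B), $\log\mathcal K$ is convex.

For $s\ge0$ we have $\Phi^s\le C$ on the disc $|z|\le e^{-2\pi s}$. The mean value inequality gives $\mathcal K(s)\le Ce^{4\pi s}$. A convex function that is bounded above on $[0,\infty)$ is nonincreasing there. Hence
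$$\mathcal K(s)\le\mathcal K(0)e^{4\pi s}\qquad(s\ge0).$$

Now $\Phi^0=\Phi$. **Since $\rho\le12\pi$, every entire function in $L^2(\nu)$ is affine.** By our choice of origin, $z$ is orthogonal to $1$ in $L^2(\nu)$. Therefore $\mathcal K(0)=1/Z$. Testing $\mathcal K(s)$ with $F=1$ gives
$$\int e^{-\rho\Phi^s}\ge Ze^{-4\pi s}\qquad(s\ge0).$$

Let $f=\frac1l\sum_{j=1}^{l-1}\mathbf 1_{F_{j/l}}$. For $s\ge0$ we have $\Phi^s\ge\Phi+sf$, and so $\int e^{-\rho sf}\nu\ge e^{-4\pi s}$. Equality holds at $s=0$. Differentiating there gives
$$\frac1l\sum_{j=1}^{l-1}\nu(F_{j/l})\le\frac{4\pi}\rho.$$
Since $\nu(F_a)$ is monotone in $a$, letting $l\to\infty$ finishes the proof. ∎

### 5.3. The monotonicity formula

Put $\gamma(a)=\beta e^{-\beta a}/(1-e^{-\beta})$. By the definition of $\beta$,
$$\int_0^1\gamma=1,\qquad\int_0^1a\gamma=\frac{4\pi}\rho,\qquad\gamma'=-\beta\gamma .$$
Define
$$\mathcal L(u)=\gamma(1)\,\mathcal E_1(\Phi)+\beta\int_0^1\gamma(a)\,\mathcal E_a(\Phi)\,da+\frac1\rho\log Z .$$

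Adding a constant $b$ to $\Phi$ adds $ab$ to $\mathcal E_a$ and $-\rho b$ to $\log Z$. Replacing $\Phi$ by $\Phi(\Lambda\,\cdot)$ adds $\frac{a^2}{4\pi}\log\Lambda$ to $\mathcal E_a$ and $-2\log\Lambda$ to $\log Z$. Integration by parts gives
$$\gamma(1)+\beta\int_0^1 a\gamma=1,\qquad\gamma(1)+\beta\int_0^1 a^2\gamma=\frac{8\pi}\rho .$$
So $\mathcal L$ depends only on $u$, and it is invariant under dilations and translations. It is also Lipschitz with respect to the supremum norm of $\Phi$.

**Proposition 8.** *Let $u$ be a smooth solution of (15) whose time slices are admissible, locally uniformly in time. Then*
$$\mathcal L(u(t_2))-\mathcal L(u(t_1))=\int_{t_1}^{t_2}\mathcal R(u(t))\,dt,$$
*where*
$$\mathcal R(u)=\gamma(1)\int hu+\beta\int_0^1\gamma(a)\int h\,d\mu_a\,da-\int h\nu .$$
*Every admissible $u$ satisfies $\mathcal R(u)\ge0$. If $\mathcal R(u)=0$, then $u=\Lambda^2U(\Lambda(\cdot-z_0))$ for some $\Lambda>0$ and $z_0\in\mathbb C$.*

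*Proof.* **The derivative.** Put $\Phi(t)=\Phi(t_1)+\int_{t_1}^th$. This function has Laplacian $u(t)$ and differs from $\Phi(t_1)$ by a bounded function. So it is a potential of $u(t)$.

The functions $t\mapsto\mathcal E_a(\Phi(t))$ are locally Lipschitz, uniformly in $a$. If $\mu_a$ is the minimizer at time $t$, then for all $s$
$$\mathcal E_a(\Phi(s))\le\mathcal E_a(\Phi(t))+\int\big(\Phi(s)-\Phi(t)\big)\,d\mu_a .$$
So the derivative equals $\int h\,d\mu_a$ wherever it exists. Also $\frac d{dt}\log Z=-\rho\int h\nu$. Fubini's theorem gives the formula.

**The sign.** Since $\mu_a\le u\,dz$ has mass $a$,
$$\int h\,d\mu_a\ge\int_0^ah_*. \tag{24}$$
The first two terms of $\mathcal R$ therefore sum to at least $\int_0^1\gamma h_*$. Also $\int h\nu=\int_0^1nh_*$ and $h_*=-\log n$. Hence
$$\mathcal R\ge\int_0^1(n-\gamma)\log n=\int_0^1(n-\gamma)\log\frac n\gamma+\beta\Big(\frac{4\pi}\rho-\int_0^1a\,n\Big).$$
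The first term on the right has a nonnegative integrand. The second is nonnegative by Proposition 7.

**Equality.** Suppose that $\mathcal R=0$, and translate as in §5.2. Then $n=\gamma$. So $h=\beta\theta+\text{const}$, where $\theta$ is smooth and is uniformly distributed on $(0,1)$ under $u\,dz$.

Since $n=\gamma$, equality holds throughout (22). Thus (23) and (24) are both equalities for almost every $a$. For such $a$ this forces
$$\mu_a=u\,\mathbf 1_{\{\theta<a\}}\,dz,\qquad\sigma_a=u\,\mathbf 1_{\{\theta>a\}}\,dz .$$
It follows that
$$\psi_a+\chi_a-\Phi-\frac a{2\pi}\log|z|$$
is harmonic and bounded on $\mathbb C\setminus\{0\}$, and hence constant.

Let $z\neq0$ satisfy $\theta(z)=a$ and $\nabla\theta(z)\ne0$. Then $z$ lies in the supports of both $\mu_a$ and $\sigma_a$. The $C^1$ minorants $\psi_a$ and $\chi_a$ both touch $\Phi$ at $z$, so their gradients equal $\nabla\Phi$ there. Therefore
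$$\nabla\Phi(z)=\frac{\theta(z)}{2\pi}\,\frac z{|z|^2}.$$
As $a$ varies over a set of full measure, such points are dense, because $\theta$ is not constant on any open set. So the identity holds for all $z\ne0$.

Thus $\Phi$ is radial, $\theta(r)=\int_{B_r}u$, and $\log u+\rho\Phi=\beta\theta+\text{const}$. Apply $r\partial_r$ to the last identity. We find that $r\theta'=2\pi r^2u$, as a function of $\theta$, solves (3) and vanishes at $0$. So $r\theta'=P(\theta)$, and $u$ is a dilate of $U$. ∎

### 5.4. Proof of Theorem 6

By (20), (21) and dilation invariance, $\mathcal L(u(t))$ is bounded. It is nondecreasing, so it has limits $\mathcal L_\pm$ as $t\to\pm\infty$.

Take $t_j\to\pm\infty$. By parabolic estimates, the solutions $\Lambda(t_j)^{-2}u(z/\Lambda(t_j),t_j+t)$ subconverge locally smoothly to a solution satisfying (20). By (21) and dominated convergence, their potentials converge uniformly on $\mathbb C$ at each time. So $\mathcal L\equiv\mathcal L_\pm$ along the limit. By Proposition 8, almost every slice of the limit is a translate of a dilate of $U$. Hence $\mathcal L_-=\mathcal L(U)=\mathcal L_+$.

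So $\mathcal L(u(t))$ is constant. By Proposition 8 and continuity, for every $t$ we have $u(t)=\Lambda^2U(\Lambda(\cdot-z_0))$. The functions $z_0(t)$ and $\Lambda(t)$ are smooth, since the maximum of $U$ is nondegenerate.

For such a slice, $h=2\pi\beta\,(z-z_0)\cdot\nabla\Phi+\text{const}$. The equation $u_t=\Delta h$ becomes
$$\frac{\dot\Lambda}\Lambda\operatorname{div}\big((z-z_0)u\big)-\dot z_0\cdot\nabla u=2\pi\beta\operatorname{div}\big((z-z_0)u\big).$$
Comparing even and odd parts about $z_0$ gives $\dot\Lambda=2\pi\beta\Lambda$ and $\dot z_0=0$. Finally, (20) gives $\Lambda|z_0|\le C$, so $z_0=0$. ∎

## 6. Proof of Theorem 1(c)

By Theorem 6, every subsequential limit of (19) equals $e^{4\pi\beta s}U(e^{2\pi\beta s}y)$. So the whole family converges, and $\lambda(t+1)/\lambda(t)\to e^{2\pi\beta}$. Hence $t^{-1}\log\lambda\to2\pi\beta$. The limit of $J/t$ follows from (b). ∎

## 7. Proof of Theorem 2

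With $w=v+\log\rho$, equation (1) reads $-\Delta w+Q=e^w$, and $\int e^w=8\pi k$. A conformal change of metric transforms this into an equation of the same form with the same $\rho$. So we may assume that $g$ is Euclidean near a point $p=0$.

### Three tools

**Blow-up** [BM, Li]. Suppose that $-\Delta\xi_j=e^{\xi_j}+f_j$ on a planar domain, with $f_j$ bounded in $C^1$ and $\int e^{\xi_j}\le C$. Then a subsequence is locally bounded above outside a finite set of blow-up points. If $\xi_j$ has bounded oscillation on a circle enclosing just one such point, then that point carries mass $8\pi$. Inside the circle,
$$e^{\xi_j}\asymp\delta_j^2\,(\delta_j+|x-x_j|)^{-4}, \tag{25}$$
where $\delta_j\to0$ and $x_j$ tends to the point.

**Bol's inequality** [Ba]. A disc with Gauss curvature at most $1/2$, area $m$ and perimeter $L$ satisfies $2L^2\ge m(8\pi-m)$.

**A Pohozaev identity.** On a Euclidean disc $\Omega$, write
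$$\xi=V-\frac1{2\pi}\int_\Omega\log|\cdot-y|\,e^{\xi(y)}\,dy,\qquad m=\int_\Omega e^\xi.$$
Integrate $(x-b)\cdot\nabla e^\xi$ by parts and symmetrize the double integral. For any $b\in\mathbb R^2$ this gives
$$\frac{m(m-8\pi)}{4\pi}=\int_\Omega(x-b)\cdot\nabla V\,e^\xi-\int_{\partial\Omega}(x-b)\cdot\mathbf n\;e^\xi. \tag{26}$$

Suppose that (25) holds on $\overline\Omega$, with blow-up at the centre. Suppose also that $\nabla V$ is bounded on $\Omega$, and that $\nabla^2V$ is bounded on the concentric disc $\frac12\Omega$. Take $b$ to be the barycentre of $e^\xi$ on $\Omega$. Then $\nabla V$ can be replaced by $\nabla V-\nabla V(b)$ in (26).

The boundary and the region $\Omega\setminus\frac12\Omega$ contribute $O(\delta^2)$, while $\int_{\frac12\Omega}|x-b|^2e^\xi\asymp\delta^2\log\frac1\delta$. Hence
$$|m-8\pi|\le C\delta^2\log\tfrac1\delta. \tag{27}$$
If in addition $\nabla^2V\le-I$ on $\frac12\Omega$, then
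$$m\le8\pi-c\,\delta^2\log\tfrac1\delta. \tag{28}$$

### The construction

Let $W$ be a smooth radial function on $\mathbb R^2$ with $W'(r)<0$ for $r>0$, such that $W=-|y|^2$ for $|y|\le1$ and $W=-4\log|y|$ for $|y|\ge2$. Put
$$Q_\varepsilon=2K_g+q_0+\Delta\big[W(x/\varepsilon)\big],\qquad q_0=\frac{8\pi(k+1)-4\pi\chi(M)}{|M|}>0 .$$
The last term of $Q_\varepsilon$ is supported in $\overline{B_{2\varepsilon}}$ and has integral $-8\pi$. So $\int Q_\varepsilon=8\pi k$.

Suppose that solutions $w=w_\varepsilon$ exist along a sequence $\varepsilon\to0$. We pass to subsequences freely. If $G$ is the Green function, then
$$w=\bar w+\Gamma_\varepsilon+\int G(\cdot,y)\,e^{w(y)}dy,\qquad\Gamma_\varepsilon=-\int G(\cdot,y)\,Q_\varepsilon(y)\,dy. \tag{29}$$
Away from $p$, the functions $\Gamma_\varepsilon$ converge smoothly. Near $p$, the difference between $\Gamma_\varepsilon$ and $W(x/\varepsilon)-4\log\varepsilon$ is bounded in $C^2$. Since $G\ge-C$,
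$$\int_{B_\varepsilon}e^w\ge c\,\varepsilon^{-2}e^{\bar w}. \tag{30}$$
In particular $\bar w\to-\infty$.

Let $p_1,\dots,p_l$ be the blow-up points in $M\setminus\{p\}$. By (29), $w-\bar w$ is locally bounded away from these points and $p$. So each $p_i$ carries mass $8\pi$, and $l\le k$. On small disjoint isothermal discs $\Omega_i$ centred at $p_i$, estimate (25) holds with $\delta_i^2\asymp e^{\bar w}$. By (29), the masses $m_i=\int_{\Omega_i}e^w$ satisfy (27).

**Case 1: $l=k$.** On $\Omega_i$, the metric $e^wg$ has Gauss curvature $\frac12(1-q_0e^{-w})\le\frac12$. The square of its perimeter is $O(e^{\bar w})$. Bol's inequality gives $m_i\ge8\pi-Ce^{\bar w}$. With (30), this makes the total mass larger than $8\pi k$ for small $\varepsilon$, a contradiction.

**Case 2: $l<k$.** The point $p$ carries mass $m=8\pi(k-l)\ge8\pi$. Apply (26) with $b=0$ on a small fixed disc $B_r$. By (29), $V-W(x/\varepsilon)$ has bounded gradient on $B_r$ and bounded Hessian on $B_{r/2}$. Since the mass in $B_r$ concentrates at $0$, we get
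$$\frac{m(m-8\pi)}{4\pi}=\int_{B_r}\frac x\varepsilon\cdot\nabla W\Big(\frac x\varepsilon\Big)\,e^w+o(1).$$
But $y\cdot\nabla W(y)\le-c\min(|y|^2,1)$. So $m=8\pi$ and $l=k-1$. Moreover, the mass in $B_r\setminus B_{\eta\varepsilon}$ tends to zero for every $\eta>0$.

Put $\xi(y)=w(\varepsilon y)+2\log\varepsilon$. Then $-\Delta\xi=e^\xi-\Delta W-\varepsilon^2q_0$ and $e^\xi\rightharpoonup8\pi\delta_0$. For $|y|\le r/\varepsilon$ and a suitable constant $c_\varepsilon$,
$$\xi(y)=c_\varepsilon+W(y)+\frac1{2\pi}\int_{B_{r/\varepsilon}}\log\frac{1+|z|}{|y-z|}\,e^{\xi(z)}dz+O(1). \tag{31}$$
The only blow-up point of $\xi$ is $0$, and (31) bounds its oscillation on $\partial B_2$. So (25) holds for $\xi$ on $B_2$, with some $\delta\to0$.

For $\xi$ and $\Omega=B_1$, the function $V$ has bounded gradient, and $\nabla^2V=-2I+o(1)$ on $B_{1/2}$. By (28),
$$\int_{B_1}e^\xi\le8\pi-c\,\delta^2\log\tfrac1\delta. \tag{32}$$

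We show that the rest of $M$ cannot make up this deficit. At $|y|=1$ the kernel in (31) is nonnegative, so $c_\varepsilon\le2\log\delta+C$.

Now let $|y|\ge1$. For $|z|\le\frac12$ the kernel is at most $\log3$. For the other $z$, which carry mass $o(1)$, it is at most $\log(1+2|y|/|y-z|)$. By Jensen's inequality, for $s\ge1$,
$$\int_{s\le|y|\le r/\varepsilon}e^\xi\le C\delta^2\sup_z\int_{|y|\ge s}|y|^{-4}\Big(1+\frac{2|y|}{|y-z|}\Big)dy\le C\delta^2s^{-2}.$$

Taking $s=r/(2\varepsilon)$ gives $e^{\bar w}\le C\varepsilon^2\delta^2$. Hence $\delta_i\le C\varepsilon\delta$, and (27) gives
$$m_i=8\pi+o\big(\delta^2\log\tfrac1\delta\big).$$
Taking $s=1$, and using the bound on $e^{\bar w}$, shows that the mass outside $B_\varepsilon\cup\bigcup_i\Omega_i$ is $O(\delta^2)$. With (32), the total mass is less than $8\pi k$, again a contradiction.

So (1) has no solution with $Q=Q_\varepsilon$ for all small $\varepsilon$. ∎
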